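\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{isometry_thm}{Isometry Theorem~\ref{isometry_theorem}}
\newtheorem*{extension_thm}{Extension Theorem~\ref{extension_theorem}}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\D{\mathcal D}
\def\scl{\textnormal{scl}}
\def\rot{\textnormal{rot}}
\def\area{\textnormal{area}}
\def\PSL{\textnormal{PSL}}
\def\til{\widetilde}

\begin{document}

\title{Isometric subgroups of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An injective homomorphism between free groups can decrease stable commutator
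length. We prove that this never happens when the domain has rank two, which
is the Isometry Conjecture of Calegari and Walker. In any rank, the same holds
for homomorphisms that are injective on homology, and for all embeddings with
compressed image. More generally, if a virtually RFRS group is obtained from a
subgroup by solving an $\ell^2$-nonsingular system of equations, then bounded
cohomology classes extend from the subgroup with no increase in norm. It follows
that a minimal genus Seifert surface is isometrically embedded in its complement,
and that every injective endomorphism of the modular group is an isometry.
\end{abstract}

\maketitle

\section{Introduction}

Many questions in low-dimensional topology ask for the simplest surface bounding
a given curve, and whether a simpler one appears when the ambient space is enlarged.
The stable form of this complexity is the {\em stable commutator length} $\scl$, a
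pseudo-norm on the space $B_1^H(G)$ of homogenized $1$-boundaries of a group $G$
(see \S~\ref{scl_subsection}). When $G$ is free, the unit ball is a rational polyhedron
\cite{Calegari_rational}, and its best understood faces come from hyperbolic geometry.
If $G=\pi_1(\Sigma)$, the geodesics that virtually bound immersed surfaces in $\Sigma$
span the cone on a face of codimension one \cite{Calegari_faces}. Calegari--Louwsma
\cite{Calegari_Louwsma} and Walker \cite{Walker} found large families of such geodesics.
Much less is known about the rest of the polyhedron, and one would like to
carry information from one part of it to another by homomorphisms.

A homomorphism $\phi:K\to G$ never increases $\scl$. We call it an {\em isometry} if
$\scl(\phi(c))=\scl(c)$ for every $c\in B_1^H(K)$. An injective homomorphism
$F_3\to F_2$ need not be an isometry (Example~\ref{rank_three_example}). On the other hand,
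Calegari and Walker \cite{Calegari_Walker} showed that a random homomorphism between
free groups is one, and their {\em Isometry Conjecture} asserts that every injective
homomorphism from $F_2$ to a free group is one. For the single chain $[x,y]$ this
amounts to the sharp lower bound $\scl\ge 1/2$ of Duncan and Howie \cite{Duncan_Howie}, applied to
commutators. The other known isometries have special forms. They include
homomorphisms that send basis elements to powers of basis elements
\cite{Calegari_sails}, certain maps between graphs of groups \cite{Chen}, and homomorphisms
induced by inclusions of surfaces with boundary \cite{Marchand}.

\medskip

A subgroup of a free group is {\em compressed} if no subgroup containing it has
smaller rank. Our main result is the following.

\begin{isometry_thm}
Let $\phi:F_r\to F$ be an injective homomorphism between finitely generated free groups.
Then $\phi$ is an isometry for stable commutator length in each of these cases:
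\begin{enumerate}
\item $r=2$;
\item $\phi$ is injective on first homology;
\item the image of $\phi$ is compressed.
\end{enumerate}
\end{isometry_thm}

Case (1) is the Isometry Conjecture. Case (2) removes the hypothesis that $\phi$ is
geometric from Theorem~A of \cite{Marchand}. Case (3) contains the other two, but it
uses a theorem of Jaikin-Zapirain \cite{Jaikin_rigid} which they do not need.
The proof also locates the extremal surfaces: every extremal surface for a chain in a
compressed subgroup lies in the largest subgroup of the same rank containing it
(Corollary~\ref{extremal_corollary}).

The phenomenon is not confined to free groups. The terms in the next statement are
defined in \S~\ref{presentation_subsection} and \S~\ref{rfrs_subsection}.

\begin{extension_thm}
Let $G$ be a finitely generated virtually RFRS group with an $\ell^2$-nonsingular
presentation relative to a subgroup $K$. Then every class in $H_b^*(K;\R)$ is the
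restriction of a class of the same norm in $H_b^*(G;\R)$. If moreover
$H_2(K;\R)\to H_2(G;\R)$ is onto, then $K\to G$ is an isometry for stable commutator length.
\end{extension_thm}

For example, a minimal genus Seifert surface is isometrically embedded in its
complement. For the boundary curve of the surface this follows from Gabai's theorem
\cite{Gabai} that singular surfaces are no more efficient than embedded ones; we obtain it for all
chains on the surface. We also deduce that the virtual immersion problem has the same
answer in a hyperbolic surface and in any cover with compressed fundamental group.
In the modular orbifold, the answer is unchanged by an infinite family of substitutions
in the letters $R$ and $L$.

\medskip

A retract is always isometrically embedded. The subgroups above are usually not
retracts, but we show that they become retracts, in a suitable sense, in an infinite
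cyclic cover of a finite cover. Such a cover is amenable, so one can average the
retraction. The principle that $\ell^2$-acyclicity produces a product structure in such
a cover is due to Agol \cite{Agol} and Kielak \cite{Kielak}. Kielak--Linton
\cite{Kielak_Linton} and Fisher \cite{Fisher} used it to find free kernels, and
Proposition~\ref{free_factor_proposition} is a relative version of their results. Its proof
combines Kielak's theorem with a truncation argument from Ranicki's work on finite
domination \cite{Ranicki}, and with a theorem of Dicks and Dunwoody \cite{Dicks_Dunwoody}.
Averaging bounded cochains over an amenable action goes back to Gromov \cite{Gromov}.

Section~\ref{background_section} collects the results we quote, and
\S~\ref{proof_section} contains the proof of Theorem~\ref{isometry_theorem}.
In \S~\ref{generalize_section} we prove Theorem~\ref{extension_theorem} and treat knots,
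residually free groups and the modular group. The consequences for immersed surfaces
are in \S~\ref{immersion_section}.

\section{Background}\label{background_section}

\subsection{Stable commutator length}\label{scl_subsection}

Let $B_1(G)$ be the space of real $1$-boundaries in the bar complex of $G$, and let
$B_1^H(G)$ be its quotient by the relations $g^k=kg$ and $hgh^{-1}=g$. We use two
descriptions of $\scl$, both from \cite{Calegari_scl}, \S~2.6.

For the first, let $G=\pi_1(X)$ be free. Let $c=\sum g_l$ be a null-homologous sum of
nontrivial elements, represented by loops $\gamma_l$ in $X$. An {\em admissible surface of degree $n$}
is a compact oriented surface $S$ without closed components, together with a map to $X$ whose
restriction to $\partial S$ factors through an orientation-preserving $n$-fold covering of
$\coprod\gamma_l$. Then
\begin{equation}\label{surface_formula}
\scl(c)=\inf_S \frac{-\chi(S)}{2n},
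\end{equation}
and a surface attaining the infimum is {\em extremal}. Chains of this form determine $\scl$
on all of $B_1^H(G)$, by homogeneity and continuity.

For the second, let $G$ be any group. For $z\in B_1(G)$, let $\|z\|_G$ be the infimum of the
$\ell^1$ norms of the $2$-chains in $G$ with boundary $z$. Then
\begin{equation}\label{fill_formula}
\scl\Bigl(\sum t_lg_l\Bigr)=\lim_{k\to\infty}\frac{1}{4k}\Bigl\|\sum t_lg_l^k\Bigr\|_G .
\end{equation}

\subsection{Relative presentations}\label{presentation_subsection}

Let $K$ be a subgroup of $G$, and suppose that
$$G=\langle K,a_1,\dots,a_q \mid \rho_1,\dots,\rho_p\rangle .$$
Attach $q$ loops and $p$ disks to an Eilenberg--MacLane space $Y$ for $K$, to get a space $X$
with $\pi_1(X)=G$. Let $\til Y$ be the preimage of $Y$ in the universal cover $\til X$. The
rational cellular chain complex of $(\til X,\til Y)$ has only two terms, $C_2=(\Q G)^p$ and
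$C_1=(\Q G)^q$. The boundary map is right multiplication by the matrix $J$ of Fox derivatives
$\partial\rho_i/\partial a_j$.

The components of $\til Y$ are indexed by $G/K$. Since $\til X$ is simply connected,
$H_1(\til X,\til Y;\Q)$ is the kernel $\Delta$ of the augmentation $\Q[G/K]\to\Q$. So there is an
exact sequence of left $\Q G$-modules
\begin{equation}\label{exact_sequence}
C_2\xrightarrow{\;J\;}C_1\longrightarrow\Delta\longrightarrow 0 .
\end{equation}
We call the presentation {\em $\ell^2$-nonsingular} if $J$ is injective on $\ell^2(G)^p$.
Equivalently, the second $\ell^2$-Betti number of the pair $(X,Y)$ is zero.

\subsection{RFRS groups}\label{rfrs_subsection}

Following Agol \cite{Agol}, a group $G$ is {\em RFRS} if there is a chain $G=G_0\ge G_1\ge\cdots$ of
finite index normal subgroups with trivial intersection, such that each $G_{i+1}$ contains the
kernel of $G_i\to H_1(G_i;\Q)$. Such groups are torsion-free, and the property passes to subgroups.
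Free groups are RFRS, and virtually special groups are virtually RFRS.

For an RFRS group, $\Q G$ embeds in a skew field $\D(G)$, the {\em Linnell field}; see \cite{Kielak}.
We need three facts about it. First, a matrix over $\Q G$ with $p$ rows is injective on $\ell^2(G)^p$ if
and only if its rows are linearly independent over $\D(G)$. Second, $\D(G)$ is {\em universal}: if the
rows become independent under some ring homomorphism from $\Q G$ to a skew field, then they
are independent over $\D(G)$. This is due to Linnell \cite{Linnell} for free groups and to
Jaikin-Zapirain \cite{Jaikin_universal} in general.

The third fact concerns Novikov rings. Given $\psi:G'\to\Z$, let $\Lambda^+$ be the ring of formal
rational combinations of elements of $G'$ having only finitely many terms in $\{\psi\le k\}$ for each $k$.
Let $\Lambda^-$ be the corresponding ring for $-\psi$.

\begin{theorem}[Kielak]\label{kielak_theorem}
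Let $G$ be a nontrivial finitely generated RFRS group. Let $J$ be a homomorphism between finitely
generated free $\Q G$-modules which becomes an isomorphism over $\D(G)$. Then there are a finite index
subgroup $G'$ and a surjection $\psi:G'\to\Z$ such that $\Lambda^+\otimes_{\Q G'}J$ and
$\Lambda^-\otimes_{\Q G'}J$ are both isomorphisms.
\end{theorem}

This is Theorem~5.2 of \cite{Kielak} for a complex with two terms. That theorem provides a nonempty
open set of characters of $G'$ which is invariant under all nonzero scalars, and we take $\psi$ to be
a primitive integral character in this set.

\subsection{Almost stability}

Two functions on a set are {\em almost equal} if they differ at finitely many points. The following is
the Almost Stability Theorem (\cite{Dicks_Dunwoody}, III.8.5), for rational valued functions.

\begin{theorem}[Dicks--Dunwoody]\label{almost_stability}
Let a group $N$ act on a set $E$ with finite stabilizers. Let $\mathcal V$ be an $N$-invariant almost
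equality class of functions $E\to\Q$. Then $\mathcal V$ is the vertex set of a tree on which $N$ acts
with finite edge stabilizers.
\end{theorem}

\subsection{Compressed subgroups}\label{compressed_subsection}

Let $F$ be free on $a_1,\dots,a_q$, with Cayley tree $T$. For $w\in F$, write
$[w]\in C_1(T;\Q)=(\Q F)^q$ for the chain carried by the path from $1$ to $w$. Its coordinates are the
Fox derivatives of $w$, and
\begin{equation}\label{derivation}
[gw]=[g]+g[w],\qquad [w^{-1}]=-w^{-1}[w],\qquad \partial[w]=w-1 .
\end{equation}
We say that $w_1,\dots,w_r$ are {\em independent} if $[w_1],\dots,[w_r]$ are left linearly independent
over $\D(F)$. The subgroups generated by such words are the {\em $L^2$-independent} subgroups of
\cite{Antolin_Jaikin}. Compressed subgroups were introduced in \cite{Dicks_Ventura}, and the two notions agree.

\begin{theorem}[Jaikin-Zapirain \cite{Jaikin_rigid}]\label{jaikin_theorem}
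Every basis of a finitely generated compressed subgroup of $F$ is independent.
\end{theorem}

We use this only for case (3) of Theorem~\ref{isometry_theorem} and for the corollaries about general
compressed subgroups.

\section{Proof of theorem}\label{proof_section}

\begin{theorem}[Isometry theorem]\label{isometry_theorem}
Let $\phi:F_r\to F$ be an injective homomorphism between finitely generated free groups.
Then $\phi$ is an isometry for stable commutator length in each of these cases:
\begin{enumerate}
\item $r=2$;
\item $\phi$ is injective on first homology;
\item the image of $\phi$ is compressed.
\end{enumerate}
\end{theorem}

Let $x_1,\dots,x_r$ be a basis of $F_r$, and put $w_i=\phi(x_i)$. We first show that the $w_i$ are
independent. From this we construct large finite covers of the rose for $F$ which almost retract to
the rose for $F_r$, and we use them to transport surfaces. The two middle steps are carried out for
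virtually RFRS groups, since we need them again in \S~\ref{generalize_section}.

\subsection{Independent words}

\begin{lemma}\label{independent_lemma}
In each case of Theorem~\ref{isometry_theorem}, the words $w_1,\dots,w_r$ are independent.
\end{lemma}

\begin{proof}
Case (3) is Theorem~\ref{jaikin_theorem}. The augmentation $\Q F\to\Q$ takes $[w]$ to the homology class
of $w$, so case (2) follows from universality.

For case (1), fix a bi-invariant order on $F$. The formal rational combinations of elements of $F$ with
well-ordered support form the Malcev--Neumann skew field $\Q((F))$. By universality it suffices to prove
independence over this field. A vector in $\Q((F))^q$ can be read as an infinite $1$-chain in $T$.

By \eqref{derivation} we may replace $w_i$ by its inverse, so assume $w_1,w_2>1$. Put
$$v_i=(1-w_i)^{-1}[w_i]=\sum_{k\ge 0}w_i^k[w_i] .$$
The partial sums of this series are the chains $[w_i^k]$. Hence $v_i$ is the chain carried by the ray from
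$1$ to the attracting fixed point of $w_i$ in $\partial T$. Suppose $[w_1]$ and $[w_2]$ are dependent.
Then $v_1=\lambda v_2$ for some $\lambda\in\Q((F))$. The map $\partial$ extends linearly, and
$\partial v_1=\partial v_2=-1$, so $\lambda=1$. Therefore $w_1$ and $w_2$ have the same attracting fixed point,
and so they commute. This contradicts the injectivity of $\phi$.
\end{proof}

Let $w_1,\dots,w_r$ be any independent words, and let $K$ be the subgroup they generate. By
\eqref{derivation}, the vectors $[g]$ for $g\in K$ span a space whose dimension is at most the rank of $K$.
So $K$ has rank $r$, and the $w_i$ are a basis of it. Writing $h_i$ for $w_i$ regarded as an element of $K$,
we get a relative presentation
\begin{equation}\label{free_presentation}
F=\langle K,a_1,\dots,a_q\mid w_i(a_1,\dots,a_q)\,h_i^{-1},\ 1\le i\le r\rangle .
\end{equation}
The rows of its matrix $J$ are the $[w_i]$, so it is $\ell^2$-nonsingular.

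\subsection{Free factors in a cyclic cover}

\begin{proposition}\label{free_factor_proposition}
Let $G$ be an infinite, finitely generated, virtually RFRS group with an $\ell^2$-nonsingular presentation
relative to $K$. Then there are a finite index subgroup $G'$, a surjection $\psi:G'\to\Z$ with kernel $N$, and
representatives $g_i$ for the double cosets $N\backslash G/K$, such that the free product of the groups
$N_i=N\cap g_iKg_i^{-1}$ is a free factor of $N$.
\end{proposition}

\begin{proof}
{\em Step 1: $J$ splits over two Novikov rings.} Let $G_0$ be an RFRS subgroup of finite index, and regard
\eqref{exact_sequence} as a sequence of $\Q G_0$-modules. Then $C_2$ and $C_1$ are free of finite rank.
Moreover $\ell^2(G)\otimes_{\Q G}C_j=\ell^2(G_0)\otimes_{\Q G_0}C_j$, so $J$ is injective over $\D(G_0)$.

Some subset of a $\Q G_0$-basis of $C_1$ spans a complement to the image of $J$ over $\D(G_0)$. Let $C'$ be the
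$\Q G_0$-submodule it generates. The map $C_2\oplus C'\to C_1$ given by $J$ and the inclusion is an isomorphism over
$\D(G_0)$. Apply Theorem~\ref{kielak_theorem} to obtain $G'\le G_0$ and $\psi$. Inverting the map over $\Lambda^\pm$ and
projecting to the first summand gives $\Lambda^\pm$-linear maps
$$P^\pm:\Lambda^\pm\otimes_{\Q G'}C_1\to\Lambda^\pm\otimes_{\Q G'}C_2
\qquad\text{with}\qquad P^\pm\circ J=\textnormal{id} .$$

{\em Step 2: $J$ splits over $\Q N$.} Choose one $2$-cell of $(\til X,\til Y)$ in each $G'$-orbit, and say that its
translate by $g\in G'$ has {\em level} $\psi(g)$. For a formal sum of $2$-cells, let $\pi_{<0}$ retain the terms of
negative level, and let $\pi_{\ge0}$ retain the others. Both operators commute with the action of $N$.

An element of $\Lambda^+\otimes C_2$ has finitely many terms of negative level, and an element of
$\Lambda^-\otimes C_2$ has finitely many terms of non-negative level. So
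$$s=\pi_{<0}\circ P^+ +\pi_{\ge 0}\circ P^-$$
is a $\Q N$-linear map from $C_1$ to $C_2$. It satisfies $s\circ J=\pi_{<0}+\pi_{\ge0}=\textnormal{id}$. Thus
$C_1=J(C_2)\oplus\ker s$, and \eqref{exact_sequence} gives an injective $\Q N$-linear map $\sigma:\Delta\to C_1$.

{\em Step 3: a tree.} Let $E$ be the set of $1$-cells of $\til X$ outside $\til Y$. The group $N$ acts freely on $E$,
and $C_1$ is the space of finitely supported functions $E\to\Q$. Fix $v_0\in G/K$ and a set $E_0$ of representatives
for the $N$-orbits in $E$. For $v\in G/K$, define $u_v:E\to\Q$ by
$$u_v(ne)=\sigma(n^{-1}v-v_0)(e)\qquad\text{for } n\in N,\ e\in E_0 .$$
Then $u_{nv}=n\,u_v$ for $n\in N$. Also
$$u_v(ne)-u_{v'}(ne)=\sigma\bigl(n^{-1}(v-v')\bigr)(e)=\sigma(v-v')(ne),$$
so $u_v-u_{v'}=\sigma(v-v')$. This function has finite support, and it is nonzero when $v\ne v'$. Hence $v\mapsto u_v$ is
an $N$-equivariant injection of $G/K$ into an $N$-invariant almost equality class.

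Since $N$ is torsion-free, Theorem~\ref{almost_stability} gives an action of $N$ on a tree, with trivial edge stabilizers and
no inversions, whose vertex set contains $G/K$ as an invariant subset. By Bass--Serre theory, $N$ is the free product of a free group
and the stabilizers of suitable vertices, one from each orbit. Let $g_iK$ be those of the chosen vertices which lie in $G/K$.
Their stabilizers are the $N_i$.
\end{proof}

\subsection{Labelings}

Let $G$ act on the right on a set $\Omega$, and let $Z$ be a group. A {\em cocycle} is a map
$\theta:\Omega\times G\to Z$ with $\theta(\omega,gg')=\theta(\omega,g)\,\theta(\omega g,g')$.

\begin{proposition}\label{cocycle_proposition}
In the setting of Proposition~\ref{free_factor_proposition}, let $\Omega=N\backslash G$. For any group $Z$, every
cocycle $\tau:\Omega\times K\to Z$ extends to a cocycle $\theta:\Omega\times G\to Z$.
\end{proposition}

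\begin{proof}
Put $\omega_i=Ng_i$. The group $g_i^{-1}N_ig_i\le K$ fixes $\omega_i$, so $n\mapsto\tau(\omega_i,g_i^{-1}ng_i)$ is a
homomorphism $N_i\to Z$. By Proposition~\ref{free_factor_proposition}, these homomorphisms have a common extension
$\mu:N\to Z$. Define $\Phi:G\to Z$ by
$$\Phi(ng_ih)=\mu(n)\,\tau(\omega_i,h)\qquad\text{for } n\in N,\ h\in K .$$
To see that $\Phi$ is well defined, suppose $ng_ih=n'g_ih'$. Then $m=n'^{-1}n=g_ih'h^{-1}g_i^{-1}$ lies in $N_i$, and
$$\tau(\omega_i,h')=\tau(\omega_i,h'h^{-1})\,\tau(\omega_i,h)=\mu(m)\,\tau(\omega_i,h),$$
so the two values agree.

Since $\Phi(ng)=\mu(n)\Phi(g)$ for $n\in N$, the formula $\theta(Ng,g')=\Phi(g)^{-1}\Phi(gg')$ defines a cocycle.
If $g=ng_ih$ and $h'\in K$, then
$$\theta(Ng,h')=\tau(\omega_i,h)^{-1}\tau(\omega_i,hh')=\tau(Ng,h') . \qedhere$$
\end{proof}

Now return to the free group $F$. From here to the end of the section, $X$ denotes the rose with petals $a_1,\dots,a_q$.
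A {\em labeling} of a cover of $X$ assigns an element of $Z$ to each oriented edge, with inverse elements on opposite
orientations. The label of an edge path is the product of the labels along it. A word $w$ has one {\em lift} to the cover
starting at each vertex.

\begin{lemma}\label{labeling_lemma}
Let $w_1,\dots,w_r\in F$ be independent. There are a constant $b$ and finite covers $X_M$ of $X$, with degrees tending to
infinity, with the following property. Given any group $Z$, and any assignment of elements of $Z$ to the lifts of the $w_i$ to
$X_M$, there is a labeling of $X_M$ which gives all but at most $b$ of these lifts their assigned values.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{cocycle_proposition} to the presentation \eqref{free_presentation}. Let $\hat X$ be the cover of $X$
corresponding to $N$, so that its vertex set is $\Omega$. A cocycle on $\Omega\times F$ is the same thing as a labeling of $\hat X$.
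Since $K$ is free on the $w_i$, a cocycle on $\Omega\times K$ is the same thing as an arbitrary assignment of values to the lifts of
the $w_i$. So on $\hat X$, every assignment is realized by a labeling.

Let $t$ generate the deck group $G'/N\cong\Z$, and put $X_M=\hat X/\langle t^M\rangle$. Its degree is $dM$, where $d$ is the index of
$G'$ in $F$. Choose one representative of each $\langle t\rangle$-orbit of edges in $\hat X$, and of each orbit of lifts of the $w_i$.
Give the translates of these representatives by $t^k$ the level $k$. There are finitely many orbits, so there is a constant $\kappa$
such that a lift of level $k$ uses only edges with levels in $[k-\kappa,k+\kappa]$.

Pull the given assignment back to $\hat X$ and realize it by a labeling. Give each edge of $X_M$ the label of its unique preimage with
level in $[0,M)$. The image of every lift with level in $[\kappa,M-\kappa)$ then has its assigned value. So we may take $b=2\kappa rd$.
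\end{proof}

We call a lift {\em good} if it receives its assigned value, and {\em bad} otherwise.

\begin{example}[$ab$ and $ba$, part 1]
Let $\phi(x)=ab$ and $\phi(y)=ba$. This homomorphism is not injective on homology, so its image is not a retract. Take $G'=F$ and
$\psi(a)=\psi(b)=1$. The graph $\hat X$ has a vertex for each integer $k$, and two edges $a_k,b_k$ from $k$ to $k+1$. To label the lifts of
$ab$ by $x$ and those of $ba$ by $y$, we must solve
$$a_kb_{k+1}=x,\qquad b_ka_{k+1}=y$$
in $F_2$. Starting from $a_0=b_0=1$, these equations can be solved recursively in both directions. The next two steps are
$(a_1,b_1)=(y,x)$ and $(a_2,b_2)=(x^{-1}y,y^{-1}x)$.

In the abelianization, $a_k-b_k$ changes by $y-x$ at each step, so no solution is periodic. On $X_M$ the two lifts
$a_{M-1}b_0$ and $b_{M-1}a_0$ are bad, and their labels become long as $M$ grows.
\end{example}

\begin{remark}
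The finite cover is needed in general. Suppose $F$ has rank two and $w_1,w_2\in[F,F]$. In any infinite cyclic cover of $X$ the lifts are loops.
There are two of them per level, while the first Betti number grows by one per level, so their labels cannot be prescribed freely.
\end{remark}

\subsection{Surfaces}\label{surface_subsection}

Let $Y$ be the rose with petals $x_1,\dots,x_r$. Let $c$ be a null-homologous sum of nontrivial words in the $x_i$, and let $S\to X$ be
admissible for $\phi(c)$. After a homotopy, $\partial S$ is divided into {\em segments} separated by short {\em gaps}. Each segment carries a
letter $x_i^{\pm1}$ of $c$ and maps along $w_i^{\pm1}$, and each gap maps to the vertex of $X$. A path in $S$ with endpoints in gaps represents an
element of $F$, which we say is {\em carried} by $S$.

\begin{proposition}\label{surface_proposition}
Let $S$ be admissible of degree $n$ for $\phi(c)$. Suppose that $S$ carries elements $g_1,\dots,g_k$, where $k\ge0$, and that
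$w_1,\dots,w_r,g_1,\dots,g_k$ are independent. Then
$$-\chi(S)\ge 2n\,\scl(c)+2k .$$
\end{proposition}

\begin{proof}
Apply Lemma~\ref{labeling_lemma} to these $r+k$ words, and let $D$ be the degree of $X_M$. Let $Y^+$ be obtained from $Y$ by adding one new petal for
each of the $kD$ lifts of the $g_j$, and take $Z=\pi_1(Y^+)$. Assign $x_i$ to every lift of $w_i$, and assign to each lift of a $g_j$ its own petal.
The resulting labeling defines a map $X_M\to Y^+$.

Pull $X_M$ back to a $D$-fold cover $S_M$ of $S$, and map $S_M$ to $Y^+$ through $X_M$. After a homotopy, a segment of $\partial S_M$ that runs over a good
lift maps to the letter it carries. A segment that runs over a bad lift $f$ maps to $u_f^{\pm1}$, where $u_f$ is the label of $f$. We have no control over
the length of $u_f$, but we will not need any.

{\em Repairing the boundary.} Let $\ell$ be the number of segments of $\partial S$. Since $c$ is null-homologous in $F_r$, the letters $x_i$ and $x_i^{-1}$ occur
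equally often on $\partial S$. Each lift of $w_i$ to $X_M$ is run over by exactly one lift of each such segment. So each bad lift $f$ of $w_i$ is run over equally often
in the two directions. We may therefore arrange the segments over bad lifts in at most $b\ell/2$ pairs, each pair reading $u_f$ and $u_f^{-1}$.

For each pair, take an annulus mapping to the loop $u_f^{-1}x_i$. Its two boundary circles read $u_f^{-1}x_i$ and $x_i^{-1}u_f$. Glue the arc $u_f^{-1}$ of the first circle
to the segment reading $u_f$, and the arc $u_f$ of the second circle to the segment reading $u_f^{-1}$. The two segments are replaced by arcs reading $x_i$ and $x_i^{-1}$,
and the Euler characteristic drops by $2$. The gaps are untouched. After treating all pairs we have a surface $S'\to Y^+$ which is admissible of degree $Dn$ for $c$, with
$$-\chi(S')\le -D\chi(S)+b\ell .$$

{\em Compressing.} There are $m\ge kD-b$ good lifts of the $g_j$. They are the images of paths $\alpha_1,\dots,\alpha_m$ in $S'$ with endpoints on $\partial S'$, and these
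paths map to distinct new petals of $Y^+$. Make the map transverse to the midpoints of these petals, and let $\beta_1,\dots,\beta_m$ be the preimages of the midpoints.
Since $\partial S'$ maps to $Y$, the $\beta_j$ are disjoint closed oriented $1$-manifolds in the interior of $S'$. The intersection number of $\alpha_i$ with $\beta_j$ is
$\pm1$ if $i=j$ and $0$ otherwise. So the $\beta_j$ are linearly independent in $H_1(S';\Q)$, and among their components we can choose $m$ circles that are linearly independent.

Compose with the retraction $Y^+\to Y$. The chosen circles map to the vertex, so we can compress along them to get a surface $S''\to Y$ with the same boundary as $S'$.
No closed component is created. Indeed, a piece of $S'$ bounded only by chosen circles would give a linear relation among them, unless it were on both sides of each, and in that
case it would close up to a closed component of $S'$.

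Thus $S''$ is admissible of degree $Dn$ for $c$, and $\chi(S'')=\chi(S')+2m$. By \eqref{surface_formula},
$$2Dn\,\scl(c)\le-\chi(S'')\le -D\chi(S)+b\ell-2(kD-b) .$$
The numbers $b$ and $\ell$ do not depend on $M$. Divide by $D$ and let $M\to\infty$.
\end{proof}

By Lemma~\ref{independent_lemma}, the case $k=0$ of the proposition applies to every admissible surface for $\phi(c)$. Hence $\scl(\phi(c))\ge\scl(c)$. The opposite inequality
holds for every homomorphism. This completes the proof of Theorem~\ref{isometry_theorem}.

\begin{example}[$ab$ and $ba$, part 2]
Since $ab$ and $ba$ are conjugate, the chain $\phi(x-y)$ bounds an annulus, whereas $x-y$ is not null-homologous in $F_2$. The argument breaks down at the repair: one bad lift
is run over only forwards and the other only backwards, so the long labels cannot be paired. For a chain in $B_1^H(F_2)$ they can be paired, at a cost independent of $M$.
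\end{example}

\begin{example}\label{rank_three_example}
Case (1) fails in rank three. Let $\phi$ take $x,y,z$ to $a^2,b,aba^{-1}$, and let $c=[x,y]-[x,z]$. The two commutators have conjugate images, so $\phi(c)=0$. Killing $z$ takes $c$ to
$[x,y]$, so $\scl(c)\ge1/2$.
\end{example}

\subsection{Extremal surfaces}

Let $K\le F$ be compressed of rank $r$. Ascending chains of subgroups of bounded rank in a free group terminate \cite{Takahasi}. So $K$ is contained in a subgroup $\overline K$ which is
maximal among subgroups of rank $r$.

\begin{corollary}\label{extremal_corollary}
The subgroup $\overline K$ is unique. Let $c$ be a null-homologous sum of nontrivial elements of $K$, and let $S\to X$ be admissible of degree $n$ for $c$. If
$-\chi(S)<2n\,\scl(c)+2$, then $S$ lifts to the cover of $X$ corresponding to $\overline K$. In particular, every extremal surface lifts.
\end{corollary}

\begin{proof}
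Let $w_1,\dots,w_r$ be a basis of $K$. It is independent by Theorem~\ref{jaikin_theorem}. The vectors $[g]$ for $g\in\overline K$ span a space of dimension at most $r$, so this space is the
span $V$ of the $[w_i]$.

Now let $g\notin\overline K$. Every subgroup properly containing $\overline K$ has rank greater than $r$. So $\langle\overline K,g\rangle$ is compressed of rank $r+1$, and
Theorem~\ref{jaikin_theorem} shows that $[g]\notin V$. Hence $\overline K=\{g:[g]\in V\}$, which proves uniqueness.

If $S$ carried some $g\notin\overline K$, then Proposition~\ref{surface_proposition} with $k=1$ would contradict the hypothesis on $\chi(S)$. So every element carried by $S$ lies in
$\overline K$, and $S$ lifts.
\end{proof}

\section{Generalizations}\label{generalize_section}

The construction of $X_M$ in Lemma~\ref{labeling_lemma} used the freeness of $F$. For other groups we stay in the infinite cover, and average cochains instead of gluing surfaces.

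\subsection{Bounded cohomology}

\begin{theorem}[Extension theorem]\label{extension_theorem}
Let $G$ be a finitely generated virtually RFRS group with an $\ell^2$-nonsingular
presentation relative to a subgroup $K$. Then every class in $H_b^*(K;\R)$ is the
restriction of a class of the same norm in $H_b^*(G;\R)$. If moreover
$H_2(K;\R)\to H_2(G;\R)$ is onto, then $K\to G$ is an isometry for stable commutator length.
\end{theorem}

\begin{proof}
We may assume that $G$ is infinite. Apply Proposition~\ref{cocycle_proposition} with $Z=K$ and $\tau(\omega,h)=h$. We get a cocycle $\theta:\Omega\times G\to K$ with
$\theta(\omega,h)=h$ for all $h\in K$.

Let $G''$ be the normal core of $G'$ in $G$. The normal subgroup $[G'',G'']$ of $G$ lies in $N$, so $G$ acts on $\Omega$ through a virtually abelian quotient. Hence there is a $G$-invariant
mean $\mathfrak m$ on $\Omega$. For a bounded function $\alpha:K^k\to\R$, define $\mathcal E\alpha:G^k\to\R$ by
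$$\mathcal E\alpha(g_1,\dots,g_k)=\mathfrak m_\omega\;
\alpha\bigl(\theta(\omega,g_1),\theta(\omega g_1,g_2),\dots,\theta(\omega g_1\cdots g_{k-1},g_k)\bigr) .$$
Then $\|\mathcal E\alpha\|_\infty\le\|\alpha\|_\infty$, and $\mathcal E\alpha$ restricts to $\alpha$ on $K^k$. Also $\mathcal E$ commutes with the coboundary of the bar complex. For the first face
this is the invariance of $\mathfrak m$, for the inner faces it is the cocycle identity, and for the last face it is immediate. So $\mathcal E$ induces a right inverse of norm at most one to the
restriction map on bounded cohomology. Restriction does not increase norms, and the first assertion follows.

For the second, let $z\in B_1(K)$, and let $A$ be a $2$-chain in $G$ with $\partial A=z$. Choose a $2$-chain $A_0$ in $K$ with $\partial A_0=z$. By the hypothesis on $H_2$, we can add a cycle to $A_0$
so that $A-A_0$ is a boundary in $G$. By the Hahn--Banach theorem there is a function $f:K\to\R$ with $\|\delta f\|_\infty\le1$ and $f(z)=\|z\|_K$. Since $\mathcal E\delta f$ is a cocycle,
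$$\|z\|_K=\delta f(A_0)=\mathcal E\delta f(A_0)=\mathcal E\delta f(A)\le\|A\|_1 .$$
Thus $\|z\|_K=\|z\|_G$ for every $z\in B_1(K)$, and \eqref{fill_formula} finishes the proof.
\end{proof}

Applied to \eqref{free_presentation}, this gives a second proof of Theorem~\ref{isometry_theorem}, and extends it to bounded cohomology in all degrees. It also applies to systems of equations that are
nonsingular in the classical sense.

\begin{corollary}
Let $G=\langle K,a_1,\dots,a_q\mid\rho_1,\dots,\rho_p\rangle$ be a finitely generated RFRS group, where $K\le G$. Suppose that the matrix of exponent sums of the $a_j$ in the $\rho_i$ has rank $p$.
Then $K\to G$ is an isometry.
\end{corollary}

\begin{proof}
The matrix of exponent sums is the augmentation of $J$, so the presentation is $\ell^2$-nonsingular by universality. In the notation of \S~\ref{presentation_subsection} we also have
$H_2(X,Y;\R)=0$. Hence $H_2(K;\R)=H_2(Y;\R)$ maps onto $H_2(X;\R)$, which maps onto $H_2(G;\R)$.
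\end{proof}

\subsection{Seifert surfaces}

Let $P$ be a minimal genus Seifert surface for a nontrivial knot in $S^3$. Cut the exterior of the knot along $P$ to get a sutured manifold $M$, with two copies $P_\pm$ of $P$ in its boundary.

\begin{corollary}
The inclusion $\pi_1(P_-)\to\pi_1(M)$ is an isometry.
\end{corollary}

\begin{proof}
The surface $P$ is incompressible, so $\pi_1(P_-)$ embeds in $\pi_1(M)$, which embeds in the knot group. Knot groups are virtually RFRS, by work of Agol, Liu, Przytycki and Wise; see \cite{AFW}.
The manifold $M$ is built from $P_-\times[0,1]$ by attaching $1$-handles and $2$-handles, and this gives a presentation of $\pi_1(M)$ relative to $\pi_1(P_-)$.

Herrmann \cite{Herrmann} proved that a connected, irreducible, balanced sutured manifold with infinite fundamental group, and with $\pi_1$-injective sutures and boundary surfaces $P_\pm$, is taut if and only if
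all the $\ell^2$-Betti numbers of $(M,P_-)$ vanish. Our $M$ is taut because $P$ has minimal genus. So the presentation is $\ell^2$-nonsingular. Finally, $H_2(M;\R)=0$ by Alexander duality, and
Theorem~\ref{extension_theorem} applies.
\end{proof}

\subsection{Residually free groups and the modular group}

\begin{corollary}
If $G$ is residually free, then every homomorphism $F_2\to G$ with nonabelian image is an isometry. In particular, this holds for fundamental groups of closed orientable surfaces.
\end{corollary}

\begin{proof}
Choose a homomorphism from $G$ to a finitely generated free group $F$ which does not kill the image of $[x,y]$. The composite $F_2\to G\to F$ has nonabelian image. So it is injective, and it is an isometry by
Theorem~\ref{isometry_theorem}. Neither of the two maps increases $\scl$, so the first one is an isometry.
\end{proof}

\begin{corollary}\label{modular_corollary}
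Every injective endomorphism $\phi$ of $\PSL(2,\Z)$ is an isometry.
\end{corollary}

\begin{proof}
Write $G=\PSL(2,\Z)=\langle s\mid s^2\rangle*\langle u\mid u^3\rangle$. Its commutator subgroup $F$ is free of rank two and has index $6$. The element $\phi(s)$ is conjugate to $s$, and $\phi(u)$ is conjugate to
$u^{\pm1}$. So $\phi$ restricts to an injective endomorphism of $F$, and it takes a transversal $Q$ of $F$ in $G$ to another transversal.

Every $c\in B_1^H(G)$ can be written as $\sum t_lg_l$ with $g_l\in F$. Its transfer $c^*=\sum_{h\in Q}\sum_l t_l\,hg_lh^{-1}$ lies in $B_1^H(F)$ and does not depend on $Q$. The finite index formula
(\cite{Calegari_scl}, \S~2.7) gives $\scl_F(c^*)=6\,\scl_G(c)$. Since $\phi(c)^*=\phi(c^*)$, the corollary follows from Theorem~\ref{isometry_theorem}.
\end{proof}

\section{Immersed surfaces}\label{immersion_section}

Let $\Sigma$ be a compact oriented hyperbolic surface with nonempty geodesic boundary. A null-homologous union $c$ of oriented closed geodesics {\em virtually bounds an immersed surface} if some finite cover of $c$ is
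the oriented boundary of an orientation-preserving immersion into $\Sigma$. By \cite{Calegari_faces}, this happens if and only if
\begin{equation}\label{immersion_criterion}
\scl(c)=\area(c)/4\pi,
\end{equation}
where $\area(c)$ is the signed area enclosed by $c$.

\subsection{Covers}

An immersed surface in a cover of $\Sigma$ projects to one in $\Sigma$, but an immersed surface in $\Sigma$ has no reason to lift. For compressed covers, the existence question nevertheless has the same answer in both places.

\begin{corollary}
Let $K$ be a noncyclic compressed subgroup of $\pi_1(\Sigma)$, for instance any subgroup of rank two. Let $\Sigma_K$ be the convex core of the corresponding cover. A null-homologous union of closed geodesics in $\Sigma_K$
virtually bounds an immersed surface in $\Sigma_K$ if and only if its projection does so in $\Sigma$.
\end{corollary}

\begin{proof}
The projection is an orientation-preserving local isometry, so it preserves the right side of \eqref{immersion_criterion}. It preserves the left side by Theorem~\ref{isometry_theorem}.
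\end{proof}

\subsection{Substitutions}

Closed geodesics in the modular orbifold correspond to cyclic positive words that involve both of the letters
$$L=\begin{pmatrix}1&0\\1&1\end{pmatrix},\qquad R=\begin{pmatrix}1&1\\0&1\end{pmatrix}.$$
For such a word $U$, the number $\rot(U)$ is one sixth of the number of $R$'s minus the number of $L$'s. The criterion \eqref{immersion_criterion} becomes $\scl(U)=\rot(U)/2$; see \cite{Calegari_Louwsma}, \S~2.3.
The transpose $g^T$ of a positive word $g$ is obtained by reading $g$ backwards and exchanging the two letters.

\begin{corollary}
Let $g$ be a positive word and put $W=gg^T$. Let $U'$ be obtained from $U$ by the substitution $L\mapsto WL$, $R\mapsto WR$. Then $\scl(U')=\scl(U)$. Moreover, the geodesic of $U'$ virtually bounds an immersed surface in the
modular orbifold if and only if the geodesic of $U$ does.
\end{corollary}

\begin{proof}
Take $s=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ and $u=sR$. In $\PSL(2,\Z)$ we have $R=su$, $L=su^2$ and $sg^{-1}s=g^T$. The endomorphism $\phi$ with $\phi(u)=u$ and $\phi(s)=gsg^{-1}=Ws$ therefore induces the
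substitution. It kills no nontrivial element of finite order. Every element of infinite order is conjugate to a nonempty positive word, and $\phi$ takes such a word to another one. So $\phi$ is injective, and $\scl(U')=\scl(U)$ by
Corollary~\ref{modular_corollary}. Since $W$ has equally many $R$'s and $L$'s, we also have $\rot(U')=\rot(U)$.
\end{proof}

\begin{example}
It is shown in \cite{Calegari_Louwsma} that $R^7L^2RL$ has stable commutator length $5/12$ and virtually bounds an immersed surface. The same is therefore true of
$$(WR)^7(WL)^2(WR)(WL)$$
for every $W=gg^T$. Thus each solution of the virtual immersion problem gives solutions of arbitrarily great length with the same stable commutator length, and likewise for each non-solution.
\end{example}

\end{document}
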